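\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\grp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

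\title[T.d.l.c. groups locally of finite obliquity]{Totally disconnected locally compact groups locally of finite obliquity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider totally disconnected locally compact groups with an infinite open pro-$p$ subgroup all of whose open subgroups have finite obliquity. For $p\geq 11$, we prove that a compactly generated topologically simple group of this kind is a simple algebraic group over a local field, possibly of positive characteristic. No linear or analytic structure is assumed. More generally, a second countable group of this kind is either elementary or simple algebraic up to a discrete normal subgroup and a discrete quotient. Both statements come from a commensurator criterion for pro-$p$ groups. The proof establishes a Baer--Suzuki theorem for commensurators and recovers the local field from a Jordan division algebra of unipotent commensurations.
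\end{abstract}

\maketitle

\section{Introduction}

How much of a totally disconnected locally compact (t.d.l.c.) group is determined by a small neighbourhood of the identity? The strongest answers say that a local condition forces the group to be algebraic. Wesolek \cite{W15} proved that a second countable t.d.l.c. group with a compact open subgroup of finite rank is assembled from elementary groups and simple $p$-adic algebraic groups. Caprace and Stulemeijer \cite{CS15}, building on Pink \cite{Pi98}, obtained a similar decomposition when a compact open subgroup is linear over a local field of any characteristic. In both theorems an analytic or linear structure is present from the start; for finite rank it is supplied by Lazard's theory. That theory does not reach groups such as $SL_n(\Fp[[t]])$.

We show here that a condition on the lattice of normal subgroups, satisfied in both characteristics, is enough to force algebraicity.

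\begin{defn}
A pro-$p$ group $D$ has \textbf{finite obliquity} if there is a constant $c$ such that $N\leq M$ whenever $M,N$ are open normal subgroups with $|D:N|\geq c\,|D:M|$. An infinite pro-$p$ group is \textbf{narrow} if all of its open subgroups have finite obliquity.
\end{defn}

\begin{rmk}
Finite obliquity was introduced by Klaas, Leedham-Green and Plesken \cite{KLP97}; for formulations of the above kind see \cite{BGJMS09}. Narrow groups include congruence subgroups of simple groups over $\mathbb{Q}_p$ and over $\Fp((t))$. They also include non-linear groups, such as the Nottingham group (Section~\ref{sec:examples}). So, unlike finite rank, narrowness does not by itself yield linearity, and no classification of narrow groups is available. Linearity will have to come from the ambient locally compact group.
\end{rmk}

\subsection{Statement of results}

As in \cite{CS15}, a \textbf{topologically simple algebraic group over a local field} is a group $\mathbf{H}(\mathbf{k})/Z$, where $\mathbf{H}$ is an absolutely simple, simply connected, isotropic group over a non-archimedean local field $\mathbf{k}$ and $Z$ is the centre of $\mathbf{H}(\mathbf{k})$. The \textbf{elementary groups} \cite{W15e} are the second countable t.d.l.c. groups obtained from profinite and discrete groups by extensions and countable increasing unions of open subgroups.

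\begin{thm}\label{thm:decomp}
Let $p\geq 11$, and let $G$ be a second countable t.d.l.c. group with a narrow open pro-$p$ subgroup. If $G$ is not elementary, then it has closed characteristic subgroups
\[
\{1\}\leq G_1\leq G_2\leq G
\]
with the following properties:
\begin{enumerate}[(1)]
\item $G_1$ and $G/G_2$ are discrete;
\item $G_2/G_1$ is a topologically simple algebraic group over a local field.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:simple}
Let $p\geq 11$. A compactly generated topologically simple t.d.l.c. group with a narrow open pro-$p$ subgroup is a topologically simple algebraic group over a local field.
\end{cor}

Narrow groups are hereditarily just infinite. The locally hereditarily just infinite groups form one of the five types of compactly generated simple groups distinguished by Caprace, Reid and Willis \cite{CRW17}. To our knowledge, all known groups of this type are algebraic. Corollary~\ref{cor:simple} shows that there are no others in the narrow case. We do not assume that the group has a non-trivial contraction group, or even an infinite discrete cyclic subgroup.

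Both results come from an analogue, for pro-$p$ groups, of Margulis' commensurator criterion for arithmeticity. Write $\Comm(U)$ for the group of germs of isomorphisms between open subgroups of $U$.

\begin{thm}\label{thm:comm}
Let $p\geq 11$, and let $U$ be a narrow pro-$p$ group that is not virtually abelian. Then one of the following holds:
\begin{enumerate}[(1)]
\item every finitely generated subgroup of $\Comm(U)$ normalizes an open subgroup of $U$;
\item $\Comm(U)$ has an open normal subgroup that is a topologically simple algebraic group over a local field.
\end{enumerate}
\end{thm}

Earlier results of this kind concern groups given explicitly. Ershov \cite{Er10} computed the commensurator of the Nottingham group for $p\geq 5$, and Barnea, Ershov and Weigel \cite{BEW11} used this to exclude it from compactly generated simple groups. The linear case goes back to \cite{Pi98}.

The proof has four parts. First, $\Comm(U)$ acts on a locally compact abelian group $V$, obtained as a limit of deep sections of $U$, and a counting argument gives an element $x\neq 1$ with $(x-1)^3V=0$. Second, we prove a Baer--Suzuki theorem for commensurators (Theorem~\ref{thm:BS}), valid for every $p$. It places $x$ in a profinite group of commensurations with quotient $PSL_2(p)$. Third, a rank function on operators shows that such elements of nearly minimal rank lie in root groups, and that these root groups are locally compact Jordan division algebras. Finally, the centre of the Jordan algebra makes $V$ a finite dimensional vector space.

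The use of logarithms of unipotent elements follows Nori \cite{No87}. Recovering a field from a minimal unipotent subgroup is an idea familiar from Larsen and Pink \cite{LP11}. The classification of finite simple groups enters once, through \cite{GTT24} in Lemma~\ref{lem:finite}. We do not settle the primes $p\leq 7$, nor the case of arbitrary hereditarily just infinite groups.

\section{Generalities on narrow groups}

\subsection{Notations}
In a group, $[a,b]:=aba^{-1}b^{-1}$. In an associative ring, $\ad(a)b=[a,b]:=ab-ba$ and $\Ad(g)a:=gag^{-1}$. In a profinite group, commutator subgroups and the terms $\gamma_n$ of the lower central series are taken to be closed, and finite generation is meant topologically. The largest normal pro-$p$ subgroup of a profinite group $P$ is $O_p(P)$. If $D$ is a finitely generated pro-$p$ group, then $\Aut(D)$ is given its profinite topology, in which $O_p(\Aut(D))$ is open.

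\subsection{Basic theory}
Let $U$ be a narrow pro-$p$ group that is not virtually abelian. Fix open normal subgroups $U=N_0>N_1>\cdots$ with $|N_i:N_{i+1}|=p$ and trivial intersection.

\begin{lem}\label{lem:basic}
Let $D$ be an open subgroup of $U$.
\begin{enumerate}[(1)]
\item $D$ is just infinite and finitely generated, and no non-trivial element of $D$ has open centralizer.
\item The index $|M:[M,D]|$ is bounded as $M$ ranges over the open normal subgroups of $D$. In particular, the factors $\gamma_n(D)/\gamma_{n+1}(D)$ have bounded order.
\item There is $c$ such that, for large $i$, every closed subgroup of $N_i$ that is normalized by $D$ and is not contained in $N_{i+1}$ contains $N_{i+c}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $M\neq 1$ is closed, normal and of infinite index in $D$. Choose an open normal subgroup $M'$ not containing $M$. The open normal subgroups containing $M$ have unbounded index and none lies in $M'$, contrary to finite obliquity. So $D$ is just infinite.

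If $M$ is open and normal, every subgroup between $[M,D]M^p$ and $M$ is normal in $D$. Finite obliquity therefore bounds $|M:[M,D]M^p|$. Taking $M=D$ shows that $D$ is finitely generated. A non-trivial element with open centralizer lies in $C_D(D')$ for some open normal $D'$. Then $C_D(D')$ is open and $D$ is virtually abelian, which is excluded.

(2) By (1), $D$ is not nilpotent, so each $\gamma_n=\gamma_n(D)$ is open. The factors $\gamma_n/\gamma_{n+1}$ have bounded rank, and their exponent divides that of $D/\gamma_2$. Hence they have bounded order. Given $M$, let $n$ be least with $\gamma_n\leq M$. Finite obliquity bounds $|M:\gamma_n|$, and $\gamma_{n+1}\leq [M,D]$.

(3) Such a subgroup is open by (1). Finite obliquity first bounds its index in $N_i$ and then gives the claim.
\end{proof}

Put $\Cc:=\Comm(U)$. By Lemma~\ref{lem:basic}(1), $U$ embeds in $\Cc$, and $\Cc$ is a t.d.l.c. group with $U$ as an open subgroup. No non-trivial element of $\Cc$ has open centralizer, and the normalizer in $\Cc$ of an open subgroup $D\leq U$ is $\Aut(D)$; see \cite{BEW11}. We regard $\Aut(D)$ as a subgroup of $\Cc$, but keep its profinite topology.

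Let $g\in\Cc$. For large $i$, both $N_i$ and $gN_ig^{-1}$ are normal in $U\cap gUg^{-1}$, and the ratio of their indices is constant. So there is $c=c(g)$ with
\begin{equation}\label{eq:distortion}
N_{i+c}\leq gN_ig^{-1}\leq N_{i-c}\qquad\text{for all large } i.
\end{equation}

\subsection{Examples}\label{sec:examples}
Let an infinite pro-$p$ group have a base $U^1\geq U^2\geq\cdots$ of open subgroups, starting with the whole group, with bounded factors and with $[U^i,U^j]\leq U^{i+j}$. Let $\mf l$ be the graded Lie ring. Assume that for each $r$ there is $c$ such that the $\mf l_{\geq r}$-submodule generated by any non-zero element of any $\mf l_n$ contains $\mf l_{\geq n+c}$. Every open normal subgroup of an open subgroup containing $U^r$ then lies between $U^{n+c}$ and $U^n$ for some $n$. So the group is narrow.

The assumption holds for $\mf l=\mf s\otimes t\Fp[t]$ with $\mf s$ a finite simple Lie ring. This covers the first congruence subgroup of a Chevalley group over the integers of any non-archimedean local field, provided that its Lie algebra over the residue field is simple. For odd $p$ the assumption also holds for the $\Fp$-algebra with basis $(e_i)_{i\geq 1}$ and $[e_i,e_j]=(j-i)e_{i+j}$, where two brackets suffice. This covers the Nottingham group, which is not linear, since it contains every countably based pro-$p$ group \cite{Ca97}.

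\subsection{Results from the literature}

\begin{thm}[Caprace, Stulemeijer {\cite[Theorem 1.1]{CS15}}]\label{thm:CS}
Let $G$ be a t.d.l.c. group with a compact open subgroup that has a faithful continuous finite dimensional representation over a local field. Then $G$ has closed normal subgroups $R\leq G'\leq G_0$ such that $R$ has an open solvable subgroup and $G_0$ is open of finite index. If $G_0\neq R$, then $G'/R$ is a direct product of one or more non-trivial closed normal subgroups of $G_0/R$, each of which is compact or a topologically simple algebraic group over a local field.
\end{thm}

\begin{thm}[Zelmanov, Kostrikin \cite{ZK90}]\label{thm:KZ}
A Lie algebra of characteristic different from $2$ that is generated by finitely many elements $a$ with $\ad(a)^2=0$ is nilpotent.
\end{thm}

\begin{thm}[Petersson \cite{Pe73}]\label{thm:Pet}
A non-discrete locally compact Jordan division ring of characteristic different from $2$ is finite dimensional over its centre, which is a local field.
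\end{thm}

\begin{fact}[Jacobson \cite{Ja58}]\label{fact:sl2}
Let $E,H,F$ be the standard basis of $\mf{sl}_2(\Fp)$, with $p$ odd, and let $n<p$. A module on which $E^n=F^n=0$ is a direct sum of symmetric powers $\Sym^i$, $i<n$, of the natural module.
\end{fact}

On such a module, $\exp(E)\exp(-F)\exp(E)$ reverses weights, and it acts as $E^i/i!$ on the vectors of weight $-i$ killed by $F$.

\section{The tangent module}

From here until Section~\ref{sec:decomp} we make the following assumption.
\begin{equation}\tag{$*$}\label{eq:standing}
\parbox{0.85\textwidth}{$U$ is a narrow pro-$p$ group that is not virtually abelian, $S\subseteq\Cc$ is finite, and $G:=\grp{U,S}$ normalizes no open subgroup of $U$.}
\end{equation}
Our goal is to prove that $U$ has a linear open subgroup when $p\geq 11$.

\subsection{A cubic element}
Consider the graph on $G/U$ with edges $\{gU,gsU\}$ for $g\in G$ and $s\in S$. It is connected and locally finite. Let $o$ be the vertex $U$, and let $U_n$ be the pointwise stabilizer of the ball of radius $n$ about $o$. Since $U$ is just infinite, \eqref{eq:standing} gives $\bigcap_nU_n=1$. By connectedness, every non-trivial element of $U$ is conjugate in $G$ to an element of $U\setminus U_1$.

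If $U_n=U_{n+1}$, then the $n$-balls about adjacent vertices have the same pointwise stabilizer, so $U_n$ is normal in $G$. This is excluded. Moreover, $U_{n+1}=\bigcap_{g\in T}gU_ng^{-1}$ for a fixed finite set $T$. By Lemma~\ref{lem:basic}(3) and \eqref{eq:distortion}, there is thus an integer $C$ with
\begin{equation}\label{eq:linear}
p\leq |U_n:U_{n+1}|\leq p^{C}\qquad\text{for all }n.
\end{equation}

\begin{lem}\label{lem:cubic}
There are $x_0\in U_1\setminus\{1\}$ and an infinite set $I\subseteq\mathbb N$ with the following property. For every $k$ and all large $m\in I$,
\[
[x_0,[x_0,[x_0,y]]]\in N_{m+k}\qquad\text{for all } y\in N_{m-k}.
\]
\end{lem}

\begin{proof}
Put $M_0:=U$ and $M_{j+1}:=\gamma_3(M_j)$. These are open normal subgroups of $U$. Let $r_j$ be greatest with $M_j\leq U_{r_j}$. We have $M_j\leq\gamma_{3^j}(U)$, and $\gamma_{Cn+1}(U)\leq U_n$ by \eqref{eq:linear}. Hence $r_j\geq\lfloor(3^j-1)/C\rfloor$. It follows that $r_{j+1}\geq\frac52r_j$ for infinitely many $j$.

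Fix a large such $j$ and put $r:=r_j$. Some $x\in M_j$ moves a vertex at distance $r+1$ from $o$. On a geodesic from $o$ to that vertex, let $v$ be the vertex at distance $r-1$ from $o$. Then $x$ fixes the $1$-ball about $v$ but not the $2$-ball. If $y$ fixes the $r$-ball about $v$, then $y\in U$. So $[x,y]\in M_j$ and $[x,[x,[x,y]]]\in M_{j+1}$, and the latter element fixes the ball of radius $\lceil3r/2\rceil$ about $v$. Translating $v$ to $o$ gives $x_r\in U_1\setminus U_2$ with
\[
[x_r,[x_r,[x_r,y]]]\in U_{\lceil 3r/2\rceil}\qquad\text{for all }y\in U_r.
\]
Pass to a subsequence along which $x_r$ converges, to $x_0\in U_1\setminus U_2$. Define $m=m(r)$ by $p^m=|U:U_{\lceil5r/4\rceil}|$, and let $I$ be the set of these $m$. For fixed $k$ and large $r$, finite obliquity and \eqref{eq:linear} give
\[
U_{\lceil3r/2\rceil}\leq N_{m+k}\leq N_{m-k}\leq U_r.
\]
The groups $N_{m-k}/N_{m+k}$ have order $p^{2k}$ and $U$ is finitely generated, so a single open subgroup of $U$ acts trivially on all of them. Thus $x_r$ and $x_0$ act on them in the same way for large $r$.
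\end{proof}

\subsection{Construction of the module}
Fix a non-principal ultrafilter $\omega$ on $\mathbb N$ containing $I$. For $j\in\mathbb Z$, define
\[
L_j:=\varprojlim_k\ \prod_{m\to\omega}N_{m+j}/N_{m+k},\qquad V:=\bigcup_jL_j,
\]
where the product is an ultraproduct. Then $V$ is a locally compact group in which the $L_j$ form a base of compact open subgroups, and $|L_j:L_{j+1}|=p$. We saw that an open subgroup of $U$ centralizes all the sections $N_{m+j}/N_{m+k}$ with $j,k$ fixed. Hence $V$ is abelian, and we write it additively.

Let $A$ be the ring of endomorphisms $a$ of $V$ for which there is $c\in\mathbb Z$ with $aL_j\subseteq L_{j-c}$ for all $j$. Let $\|a\|$ be the infimum of $p^c$ over such $c$. This is a complete, submultiplicative, ultrametric norm. By \eqref{eq:distortion}, conjugation defines a homomorphism $\Cc\to A^\times$. The group $U$ preserves each $L_j$, and Lemma~\ref{lem:cubic} says that
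\begin{equation}\label{eq:cubic}
(x_0-1)^3=0\quad\text{in }A.
\end{equation}

A \textbf{lattice} is a compact open subgroup of $V$. It has \textbf{level} $j$ if it has the same Haar measure as $L_j$. A \textbf{chain} is a strictly decreasing family of lattices indexed by $\mathbb Z$, with bounded successive indices, such that for some fixed $c$ each member of level $j$ lies between $L_{j+c}$ and $L_{j-c}$. A \textbf{flag} is a chain whose successive indices are all $p$.

Let $D\leq U$ be open. By finite obliquity, an infinite strictly descending series of open normal subgroups of $D$ with bounded factors induces a chain in $V$. An automorphism of $D$ that preserves the series preserves this chain.

\begin{lem}\label{lem:module}
Let $D$ be an open subgroup of $U$.
\begin{enumerate}[(1)]
\item The map $\Aut(D)\to A$ is continuous.
\item There is $c$ such that, for all $j$ and all $v\in L_j\setminus L_{j+1}$, the closed subgroup generated by $Dv$ contains $L_{j+c}$. In particular, a $D$-invariant lattice of level $j$ lies between $L_{j+c}$ and $L_{j-c}$.
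\item There is $l$ such that $D$ acts non-trivially on every $L_j/L_{j+l}$. The action of $\Cc$ on $V$ is faithful.
\item A finite subset of $\Cc$ that preserves a lattice normalizes an open subgroup of $U$. The group $G$ preserves no lattice.
\end{enumerate}
\end{lem}

\begin{proof}
(1) An automorphism that is trivial on $D/\gamma_{k+1}(D)$ is trivial on every $\gamma_n(D)/\gamma_{n+k}(D)$. Apply this to the chain induced by the lower central series.

(2) The group $D$ acts on $N_{m+j}/N_{m+k}$ through a finite quotient independent of $m$. So Lemma~\ref{lem:basic}(3) passes to each $L_j/L_k$.

(3) The first claim follows in the same way from Lemma~\ref{lem:basic}(2). Since $U$ is just infinite, it acts faithfully on $L_0$. The kernel of the action of $\Cc$ is therefore a discrete normal subgroup. Its elements have open centralizers, so it is trivial.

(4) A lattice is induced by subgroups $D_m$ with $N_{m+k}\leq D_m\leq N_{m+j}$, for some fixed $j,k$. An element preserving the lattice normalizes $D_m$ for $\omega$-almost all $m$. For the last claim, apply this to $S$ together with a finite generating set of $U$.
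\end{proof}

We identify $\Cc$ with its image in $A^\times$.

\begin{lem}\label{lem:char}
Either $U$ is linear over $\mathbb Q_p$, or $pV=0$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:module}(2), a closed $U$-invariant subgroup of $V$ is zero, a lattice, or $V$. The kernel of multiplication by $p$ is $G$-invariant, so it is zero or $V$. If it is zero, then $pL_0$ is a lattice. Hence $L_0$ is a free $\mathbb Z_p$-module of finite rank, and $U$ acts faithfully on it.
\end{proof}

\section{A Baer--Suzuki theorem}

\subsection{Commensurators}
The next theorem holds for every prime $p$. Its proof adapts the maximal intersection argument of Alperin and Lyons \cite{AL71}. The finiteness of the group is replaced by the finiteness of a set of invariant lattices.

\begin{thm}\label{thm:BS}
Assume \eqref{eq:standing}, and let $x\in U_1\setminus\{1\}$. There are a $G$-conjugate $y$ of $x$ and an open subgroup $D\leq U$ such that $y\in\Aut(D)\setminus O_p(\Aut(D))$.
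\end{thm}

\begin{proof}
Suppose not. Let $\Xc$ be the $G$-conjugacy class of $x$ and $\Xc_0\subseteq U_1$ its $U$-conjugacy class. The closed subgroup $D_0$ generated by $\Xc_0$ is open. Call a lattice \emph{admissible} if it is $D_0$-invariant. By Lemma~\ref{lem:module}(2), there are finitely many admissible lattices of each level. For a lattice $L$, put $\Xc_L:=\{y\in\Xc\mid yL=L\}$.

\smallskip
\emph{Step 1: if $L$ is admissible, then $\Xc_L$ preserves a flag.}
Let $Y\subseteq\Xc_L$ be a finite set containing a generating set of $D_0$. By Lemma~\ref{lem:module}(4), $Y$ normalizes an open subgroup $D\leq U$. By our supposition, $Y\subseteq O_p(\Aut(D))$. This pro-$p$ group preserves a refinement of the lower central series of $D$ with factors of order $p$. So $Y$ preserves a flag, whose members are admissible. The flags of admissible lattices form a profinite set, and the claim follows by compactness.

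Each element of $\Xc$ lies in a conjugate of $U$. Hence $\Xc_L$ acts trivially on the factors of this flag. It follows that $\grp{\Xc_L}$ preserves levels, that its orbits on lattices are finite, and that it acts on each orbit as a $p$-group.

\smallskip
\emph{Step 2: among the sets $\Xc_L$ with $L$ admissible, there is a largest one.}
By Step 1, each such set lies in one with $L$ of level $0$. So there are finitely many maximal ones, and each such set lies in a maximal one. Suppose that there are at least two. Choose distinct maximal sets $\Xc_L$ and $\Xc_{L'}$ for which $\Zc:=\Xc_L\cap\Xc_{L'}$ is maximal under inclusion.

The stabilizer $Q_0$ of $L'$ in $\grp{\Xc_L}$ is subnormal, by the end of Step 1. Take a series $Q_0\trianglelefteq Q_1\trianglelefteq\dots\trianglelefteq\grp{\Xc_L}$. We have $\Xc_L\cap Q_0=\Zc\neq\Xc_L$. Let $i$ be least with $\Xc_L\cap Q_i\neq\Zc$, and pick $y\in(\Xc_L\cap Q_i)\setminus\Zc$. Then $y$ normalizes $\Xc_L\cap Q_{i-1}=\Zc$. In the same way, some $y'\in\Xc_{L'}\setminus\Zc$ normalizes $\Zc$.

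The lattices of level $0$ preserved by $\Zc$ form a non-empty set, which is finite because $\Xc_0\subseteq\Zc$. Both $y$ and $y'$ permute this set. The intersection of its members is thus an admissible lattice preserved by $\Zc\cup\{y,y'\}$. Take a maximal set $\Xc_{L''}$ containing $\Zc\cup\{y,y'\}$. It meets both $\Xc_L$ and $\Xc_{L'}$ in sets larger than $\Zc$, so it equals both. This is a contradiction.

\smallskip
\emph{Step 3.}
Let $\Xc_{L^*}$ be the largest set from Step 2. Suppose that $go$ is equal or adjacent to $o$. Then
\[
g^{-1}\Xc_0g\subseteq\Xc\cap U\subseteq\Xc_{L_0}\subseteq\Xc_{L^*}.
\]
Hence $gL^*$ is admissible, and $g\Xc_{L^*}g^{-1}=\Xc_{gL^*}\subseteq\Xc_{L^*}$. Such elements $g$ generate $G$ as a semigroup, so $\Xc_{L^*}=\Xc$.

Now $G$ permutes the $\Xc$-invariant lattices. These are all admissible, and they include a flag. Each $g\in G$ changes all levels by the same amount, so Lemma~\ref{lem:module}(2) bounds $\|g\|\,\|g^{-1}\|$ independently of $g$. On the compact set $U\setminus U_1$, the function $u\mapsto\|u-1\|$ is bounded away from zero. Every non-trivial element of $U$ has a $G$-conjugate in that set. So $\|u-1\|$ is bounded away from zero on $U\setminus\{1\}$, contrary to Lemma~\ref{lem:module}(1).
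\end{proof}

\subsection{Finite groups with cubic elements}
From now on, $p\geq 11$. We use three results on finite groups.
\begin{itemize}
\item In a faithful characteristic $p$ representation of a $p$-solvable group with trivial $O_p$, an element of order $p$ has minimal polynomial of degree at least $p-1$ \cite[Theorem B]{HH56}.
\item Let $\Gamma$ be a group that is not $p$-solvable, with $O_p(\Gamma)=1$ and $p\geq 7$. Suppose that a non-trivial cyclic $p$-subgroup is subnormal in every proper subgroup containing it. Then $\Gamma$ is quasisimple with cyclic Sylow $p$-subgroups \cite[Theorem 3]{GTT24}.
\item Suppose that a group with non-trivial cyclic Sylow $p$-subgroups has a faithful indecomposable representation in characteristic $p$ of dimension less than $\frac23(p-1)$. Then each composition factor is a $p$-group, a $p'$-group, or $PSL_2(p)$ \cite[Theorem 1]{Fe66}.
\end{itemize}

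\begin{lem}\label{lem:finite}
Let $\Gamma$ be a finite group acting faithfully on a finite $\Fp$-vector space $W$. Let $x\in\Gamma\setminus O_p(\Gamma)$ satisfy $(x-1)^3W=0$. Then $x\in\Gamma_1\setminus O_p(\Gamma_1)$ for some subgroup $\Gamma_1$ such that $\Gamma_1/O_p(\Gamma_1)$ is $SL_2(p)$ or $PSL_2(p)$.
\end{lem}

\begin{proof}
Replace $\Gamma$ by a subgroup that is minimal subject to $x\in\Gamma\setminus O_p(\Gamma)$. Then factor out $O_p(\Gamma)$, and replace $W$ by the sum of its composition factors. By the first two quoted results, $\Gamma$ is quasisimple, and a Sylow $p$-subgroup $\Sigma$ containing $x$ is cyclic. The Schur multiplier of $PSL_2(p)$ has order $2$, so it is enough to identify $\Gamma/Z(\Gamma)$. We may thus replace $W$ by a non-trivial irreducible constituent over $\overline{\mathbb F}_p$, and $\Gamma$ by its image.

Put $M:=N_\Gamma(\grp x)$. As $\Sigma$ is cyclic, $x$ fixes exactly one point of $\Gamma/M$. Let $Y$ be a module killed by $(x-1)^{p-1}=1+x+\dots+x^{p-1}$. For $v\in Y^M$ we then have $\sum_{gM}gv=v$. So $Y^M=Y^\Gamma$. This applies to $B:=\End(W)$ and to $\End(B)$, which are killed by $(x-1)^5$ and $(x-1)^9$ respectively.

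By Burnside's theorem, $C_\Gamma(x)$ has a normal $p$-complement $Q$. Averaging over $Q$ is an $M$-endomorphism of $B$, hence a $\Gamma$-endomorphism. So the subalgebra $B^Q$ is $\Gamma$-invariant. It contains $x$, and therefore all of $\Gamma$. Thus $Q$ is central. It follows that $M=\Sigma\rtimes M'$ with $M'$ an abelian $p'$-group.

The radical of $\Fp[\Sigma]$ has a generator $u$ that is an eigenvector for $M'$. Then $u^{p-1}$ commutes with $M$, hence with $\Gamma$, and so it vanishes on $W$ by Schur's lemma. Therefore $\Sigma=\grp x$. Since $B^M=B^\Gamma$ consists of scalars, $W$ is indecomposable as an $M$-module. As a module for $u$ graded by the characters of $M'$, it is consequently a single Jordan block. So $\dim W\leq 3$, and the third quoted result gives $\Gamma/Z(\Gamma)\cong PSL_2(p)$.
\end{proof}

In view of Lemma~\ref{lem:char}, we assume until Section~\ref{sec:decomp} that $pV=0$. Let $P$ be a closed subgroup of $\Aut(D)$. The chain induced by the lower central series of $D$ has a maximal $P$-invariant refinement. We call its factors the \textbf{$P$-factors} of $V$. A $p'$-element that is trivial on all of them is trivial on $V$, so their common kernel is $O_p(P)$. Applying Lemma~\ref{lem:finite} to $\Aut(D)/O_p(\Aut(D))$, we obtain the following from Theorem~\ref{thm:BS}.

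\begin{cor}\label{cor:SL2}
Let $x\in U_1\setminus\{1\}$ satisfy $(x-1)^3=0$. There are an open subgroup $D\leq U$ and a closed subgroup $P\leq\Aut(D)$ such that $P/O_p(P)$ is $SL_2(p)$ or $PSL_2(p)$, and a conjugate of $x$ lies in $P\setminus O_p(P)$.
\end{cor}

\section{Root groups}

\subsection{Rank}
Choose $b_j\in L_j\setminus L_{j+1}$ for each $j$. In this topological basis, each $a\in A$ has a matrix with $a_{ij}=0$ for $i<j-c$, where $c$ depends on $a$. Let $a^{(n)}$ be the submatrix with $0\leq i,j<n$, and put
\[
\rk(a):=\lim_{n\to\omega}\tfrac1n\operatorname{rank}(a^{(n)}).
\]
The rank of $(ab)^{(n)}-a^{(n)}b^{(n)}$ is bounded in $n$. So the usual inequalities for matrices give
\begin{gather*}
\rk(a+b)\leq\rk(a)+\rk(b),\qquad \rk(ab)\leq\min(\rk(a),\rk(b)),\\
\rk(ab)+\rk(bc)\leq\rk(b)+\rk(abc).
\end{gather*}
The last is Frobenius' inequality. In particular, $\rk$ is unchanged under multiplication by units, and it is additive on orthogonal idempotents.

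Suppose that $a$ preserves a chain. The change to a basis adapted to the chain is a unit of $A$, and it makes $a$ block triangular. Thus $\rk(a)$ is at least the rank of the block diagonal operator induced on the factors of the chain. Equality holds if $a$ is idempotent.

\begin{lem}\label{lem:gap}
There is $\delta>0$ such that $\rk(g-1)\geq\delta$ for all $g\in\Cc\setminus\{1\}$.
\end{lem}

\begin{proof}
By finite obliquity, there is an open subgroup $D$ that lies in the closed normal subgroup of $U$ generated by any $u\in U\setminus U_1$. Take $l$ for $D$ as in Lemma~\ref{lem:module}(3). Each such $u$ acts non-trivially on every $L_j/L_{j+l}$, so $\rk(u-1)\geq1/l$. By conjugation, the same holds for all $u\in U\setminus\{1\}$.

Given $g\in\Cc\setminus\{1\}$, choose $u\in U\cap g^{-1}Ug$ that does not commute with $g$. The group commutator of $g$ and $u$ is a non-trivial element of $U$. Hence $1/l\leq\rk(gu-ug)\leq2\rk(g-1)$.
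\end{proof}

\subsection{Gradings}
For $a\in A$ with $a^5=0$, the series $\exp(a)$ is defined, and $\rk(\exp(a)-1)=\rk(a)$. Since $\ad(a)^9=0$ and $9<p$, we have $\Ad(\exp a)=\exp(\ad a)$. So a subspace of $A$ invariant under $\Ad(\exp a)$ is invariant under $\ad(a)$.

Fix a generator $\zeta$ of $\Fp^\times$.

\begin{defn}
An element $h\in\Cc$ is a \textbf{grading element} if $V=\bigoplus_{j=-2}^2V_j$, where $h$ acts on $V_j$ as $\zeta^j$.
\end{defn}

Let $h$ be a grading element. Write $\pi_j\in A$ for the projection onto $V_j$, and put $H:=\sum_jj\pi_j$. Then $A=\bigoplus_{k=-4}^4A_k$, where the elements of $A_k$ map each $V_j$ into $V_{j+k}$. We say that they have \textbf{weight} $k$. As $p\geq11$, the $A_k$ are the distinct eigenspaces of $\Ad(h)$. For a subgroup $R\leq\Cc$ and $k\neq0$, put
\begin{gather*}
R^+:=R\cap(1+A_{>0}),\qquad R^-:=R\cap(1+A_{<0}),\qquad R^0:=C_R(h),\\
\nf_k(R):=\{a\in A_k\mid\exp(a)\in R\},\qquad \nf_k:=\nf_k(\Cc).
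\end{gather*}
The groups $R^\pm$ are nilpotent of class at most $4$. By the Lazard correspondence, $\log R^\pm$ are Lie subalgebras of $A$. If $h$ normalizes $R$, then
\[
\log R^+=\bigoplus_{k>0}\nf_k(R)\qquad\text{and}\qquad\log R^-=\bigoplus_{k<0}\nf_k(R).
\]

\begin{lem}\label{lem:cell}
Let $D\leq U$ be open and normalized by $h$. Let $R$ be a closed pro-$p$ subgroup of $\Aut(D)$ normalized by $h$.
\begin{enumerate}[(1)]
\item Let $R'$ be an $h$-invariant open normal subgroup of $R$. Let $\bar u\in R/R'$ have order $p$ and satisfy $h\bar uh^{-1}=\bar u^\lambda$. If $\lambda=1$, then $\bar u$ lifts to $R^0$. Otherwise it lifts to $\exp\nf_k(R)$ for some $k$ with $\zeta^k=\lambda$.
\item $R=R^-R^0R^+=R^+R^0R^-$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $h^{p-1}=1$, there is an $h$-invariant central series of $R$ through $R'$ with factors of order $p$ and trivial intersection. A central extension of a cyclic group is abelian, and an abelian $p$-group on which $h$ acts is the sum of its eigenspaces. Lifting one step at a time, we therefore find a preimage $u$ of $\bar u$ with $huh^{-1}=u^{\tilde\lambda}$. Here $\tilde\lambda\in\mathbb Z_p$ is the root of unity lifting $\lambda$.

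Let $\lambda\neq1$. The element $X:=u-1$ is topologically nilpotent, and $\Ad(h)X=(1+X)^{\tilde\lambda}-1$. So the component of $X$ in the $\lambda$-eigenspace of $\Ad(h)$ is a power series $X+O(X^2)$. It is non-zero, so it lies in some $A_k$ with $k\neq0$, and its fifth power vanishes. Hence $X^5=0$. Now $\log u$ is defined, and $\Ad(h)\log u=\lambda\log u$.

(2) By (1), each factor of such a central series is generated by an element of $R^-$, $R^0$ or $R^+$. The decompositions follow by induction along the series and compactness.
\end{proof}

\begin{lem}\label{lem:sandwich}
Let $k>0$, and suppose that $\nf_k\neq0$ and that $\nf_j=0$ for $|j|>k$. Then $\nf_{-k}(D)\neq0$ for every open subgroup $D\leq U$.
\end{lem}

\begin{proof}
Take $0\neq e\in\nf_k$ and put $x:=\exp(e)$. We may assume that the finite group $\grp{h,x}$ normalizes $D$. Put $R:=D\grp x$. Since $h$ acts on $R/D$ as $\zeta^k$, we have $R^-=D^-$.

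Suppose that $\nf_{-k}(D)=0$. Let $\mf a$ be the span of $\Ad(R)\log R^-$. As $R=R^+R^0R^-$, all weights occurring in $\mf a$ exceed $-k$. Let $\mf s$ be the span of $\Ad(R)e$, which is a Lie algebra. Write $u\in R$ as $\exp(b)mn$ with $b\in\log R^-$, $m\in R^0$ and $n\in R^+$. The element $n$ centralizes $e$, by the maximality of $k$. Thus
\[
\Ad(u)e=\exp(\ad b)e',\qquad\text{where } e':=\Ad(m)e\in\nf_k(R).
\]
This has weights at most $k$. It lies in $e'+\mf a$, because $[b,e']=-\ad(e')b\in\mf a$. So the weights of $\mf s$ lie in $(-k,k]$. It follows that $\ad(e)^2\mf s=0$, and likewise for every $R$-conjugate of $e$.

By Theorem~\ref{thm:KZ}, finitely many $R$-conjugates of $e$ generate a finite Lie algebra. The group generated by their exponentials acts on this Lie algebra with central kernel, so it is virtually abelian. On the other hand, $[x,D]$ is a non-trivial closed normal subgroup of $D$, so it is open. Hence it is generated by finitely many elements $x\cdot ux^{-1}u^{-1}$ with $u\in D$. This makes $U$ virtually abelian, a contradiction.
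\end{proof}

\subsection{Elements of minimal rank}
Call $e\in A$ \textbf{cubic} if $e\neq0$, $e^3=0$, and $\exp(e)$ is conjugate in $\Cc$ to an element of $U_1$. Cubic elements exist by \eqref{eq:cubic}. Put
\[
\rho(e):=\rk(e)+\rk(e^2),\qquad \rho_0:=\inf\{\rho(e)\mid e\text{ cubic}\}\geq\delta.
\]
Fix $\epsilon>0$ with $C_p\,\epsilon<\delta$, where $C_p\geq4$ is a constant depending only on $p$ that arises in Step 4 below. Call a cubic element $e$ \textbf{minimal} if $\rho(e)<\rho_0+\epsilon$.

For a grading element $h$, put $d_j:=\rk(\pi_j)$ and $\rho_h:=3d_2+d_1$. All grading elements used below are conjugate to their inverses, so that $d_j=d_{-j}$. Looking at the blocks of an element $a\in A$, we then find
\begin{equation}\label{eq:rho}
\rho(a)\leq\rho_h\ \text{ if }a\in A_{\pm2},\qquad \rho(a)\leq2d_2\leq\tfrac23\rho_h\ \text{ if }a\in A_{\pm3}\cup A_{\pm4}.
\end{equation}

\begin{prop}\label{prop:triple}
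For every minimal $e$ there is a grading element $h$ such that
\begin{enumerate}[(1)]
\item $\nf_k=0$ for $|k|>2$, while $\nf_2(D)$ and $\nf_{-2}(D)$ are non-zero for every open $D\leq U$;
\item $e\in\nf_2$, and $[e,f]=H$ for some $f\in\nf_{-2}$.
\end{enumerate}
In particular, $\rho(e)=\rho_h$.
\end{prop}

\begin{proof}
We are free to replace $e$ by a $\Cc$-conjugate. So we may take $P$ as in Corollary~\ref{cor:SL2}, with $\exp(e)\in P$ mapping to a non-trivial upper unitriangular matrix.

\smallskip
\emph{Step 1: the grading.}
Let $h\in P$ be a $p'$-element lifting $\operatorname{diag}(\zeta,\zeta^{-1})$. By the Schur--Zassenhaus theorem, some $w\in P$ inverts $h$. The simple $\Fp SL_2(p)$-modules are the $\Sym^i$ with $i<p$, and a non-trivial unipotent element has one Jordan block on each. So the $P$-factors of $V$ have $i\leq2$, and at least one of them is non-trivial. Hence $h$ is a grading element. Comparing ranks on the $P$-factors gives $\rho_h\leq\rho(e)$.

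Apply Lemma~\ref{lem:cell}(1) to the preimages in $P$ of the two unitriangular groups. It shows that $\exp\nf_2(P)$ maps onto the upper one and $\exp\nf_{-2}(P)$ onto the lower one. Let $k\geq2$ be greatest with $\nf_k\neq0$. By Lemma~\ref{lem:sandwich} and conjugation by $w$, both $\nf_k(D)$ and $\nf_{-k}(D)$ are non-zero for every open $D\leq U$. So there is a cubic element of weight $k$. If $k\geq3$, then \eqref{eq:rho} gives $\rho_0\leq\frac23(\rho_0+\epsilon)$, which is false. This proves (1), and \eqref{eq:rho} now yields
\begin{equation}\label{eq:pinch}
\rho_0\leq\rho_h\leq\rho(e)<\rho_0+\epsilon.
\end{equation}

\smallskip
\emph{Step 2: a Lie algebra for $P$.}
Let $\gf=\bigoplus_k\gf_k$ be the closed span of $\Ad(P)\nf_2(P)$. It is compact, being the closed span of a compact set in a complete ultrametric $\Fp$-space. We claim:
\begin{enumerate}[(a)]
\item $\gf_k=0$ for $|k|>2$, and $\gf_{\pm2}=\nf_{\pm2}(P)$;
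\item if $E\in\gf_2$ and $\exp(E)\notin O_p(P)$, then $\ad(E)^i:\gf_{-i}\to\gf_i$ is bijective for $i=1,2$, and $[E,F]=H$ for some $F\in\gf_{-2}$;
\item $\gf_{\pm1}\subseteq\nf_{\pm1}(P)$.
\end{enumerate}

Let $z\in\nf_2(P)$ and $g\in P$. Suppose first that the image of $g$ has non-zero upper left entry. Then $g\in P^-P^0P^+$, by Step 1 and Lemma~\ref{lem:cell}(2) for $O_p(P)$. As $P^+$ centralizes $z$,
\[
\Ad(g)z\in z'+[b,z']+A_{\leq0}\qquad\text{for some }z'\in\nf_2(P),\ b\in\nf_{-1}(P).
\]
For general $g$, pick $a\in\nf_{-2}(P)$ with $\exp(a)\notin O_p(P)$. The preceding case applies to $g\exp(ta)$ for all but at most one $t\in\Fp$. The function $t\mapsto\Ad(g\exp(ta))z$ is a polynomial of degree at most $4$, so $\Ad(g)z$ is a linear combination of its values at these $t$. Together with conjugation by $w$, this proves (a). It also shows that $\gf_1$ lies in the closed span of $[\nf_2(P),\nf_{-1}(P)]$.

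By (a), the composition factors of the profinite $P$-module $\gf$ are of the form $\Sym^i$ with $i\leq2$. The maps in (b) are bijective on each factor, hence on $\gf$. Choose $F\in\gf_{-2}$ with $\ad(E)^2F=-2E$, and put $T:=[E,F]$. Then $[T,E]=2E$. The element $[T,F]+2F$ of $\gf_{-2}$ commutes with $E$, so it is zero. Thus $(E,T,F)$ is an $\mf{sl}_2$-triple. By Fact~\ref{fact:sl2}, $T$ is diagonalizable on $V$, and it commutes with $H$. On the $P$-factors of $V$, the elements $E$ and $F$ act as multiples of the standard raising and lowering operators, so the triple relations force $T$ to act as $H$. The diagonalizable operator $T-H$ vanishes on all $P$-factors, so it is zero. This proves (b).

For such $E,F$ and for $b\in\nf_{-1}(P)$, we have $[F,b]\in\nf_{-3}=0$. Hence $[E,b]$ is the conjugate of $b$ by $\exp(E)\exp(-F)\exp(E)\in P$, and it lies in $\nf_1(P)$. The elements $E$ as in (b) span $\gf_2$. This proves (c) for $\gf_1$, and conjugation by $w$ gives it for $\gf_{-1}$.

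\smallskip
\emph{Step 3: moving $e$ into a Slodowy slice.}
Write $e=\sum_ke_k$ with $e_k\in A_k$. Since $H\in\gf$ and $\exp(e)\in P$, we have $\sum_kke_k=[H,e]\in\gf$. So $e_k\in\gf_k$ for $k\neq0$. Put $E:=e_2$. It acts on the $P$-factors as $e$ does, so (b) applies to it and provides $F$.

Conjugating $e$ by $\exp(b)$, with $b\in\gf_{-1}$, adds $[b,E]$ to $e_1$. By (b) and (c), we may thus assume that $e_1=0$. Conjugating by $\exp(b)$, with $b\in\gf_{-2}$, adds $[b,E]$ to $e_0$ and leaves $e_1$ and $e_2$ unchanged. So we may also assume that $[E,e_0]=0$. Now
\[
e=E+e_0+e_{-1}+e_{-2},
\]
and the last three terms commute with $F$, by Fact~\ref{fact:sl2} and (a).

\smallskip
\emph{Step 4: $e=E$.}
Decompose $V$ under the triple $(E,H,F)$. Let $\sigma\in A$ be the projection onto $\im E$ along $\ker F$. Let $\tau\in A$ be the projection onto the sum $\ker E\cap\ker F$ of the trivial summands. Since $e_1=0$, we have $\pi_2e^2\pi_{-1}=0$, and also $\pi_2e^2\pi_{-2}=E^2$. Since $e-E$ commutes with $F$, we have $\sigma e\tau=0$. Finally, $\sigma e:\im F\to\im E$ is invertible, being $E$ plus terms of lower weight. Frobenius' inequality gives
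\[
\rk(e^2)\geq\rk(E^2)+\rk(e^2\pi_{-1}),\qquad\rk(e)\geq\rk(E)+\rk(e\tau).
\]
As $\rho(E)=\rho_h$, we deduce from \eqref{eq:pinch} that $\rk(e^2\pi_{-1})+\rk(e\tau)<\epsilon$.

Define $\phi\in A$ by $\phi(E^jv):=e^jv$ for $v\in V_{-i}\cap\ker F$ and $0\leq j\leq i\leq2$. Then $\phi=1+\phi_{-2}+\phi_{-3}+\phi_{-4}$ with $\phi_k\in A_k$. The operator $r:=e\phi-\phi E$ kills $E^jv$ for $j<i$ and sends $E^iv$ to $e^{i+1}v$. Since $e^3=0$, it follows that $\rk(r)<\epsilon$. So each homogeneous component $r_k$ has rank less than $5\epsilon$. We have
\[
r_0=[E,\phi_{-2}]+e_0,\qquad r_{-1}=[E,\phi_{-3}]+e_{-1},\qquad r_{-2}=[E,\phi_{-4}]+e_{-2}+e_0\phi_{-2}.
\]
Let $\Pi$ be the projection of $A$ onto $\ker\ad(F)$ along $\im\ad(E)$. By Fact~\ref{fact:sl2}, it is a non-commutative polynomial in $\ad(E)$ and $\ad(F)$ that depends only on $p$. It therefore multiplies ranks by at most a constant depending only on $p$. Since
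\[
e_0=\Pi r_0,\qquad e_{-1}=\Pi r_{-1},\qquad e_{-2}=\Pi(r_{-2}-e_0\phi_{-2}),
\]
all three have rank at most $C_p\,\epsilon<\delta$, for a suitable $C_p$.

By (a) and (c), $\exp(e_{-1})$ and $\exp(e_{-2})$ lie in $\Cc$. So $e_{-1}=e_{-2}=0$ by Lemma~\ref{lem:gap}. Then $e_0^3=0$ and $\exp(e_0)=\exp(e)\exp(-E)\in\Cc$, whence also $e_0=0$. Thus $e=E$, and (2) holds with $f=F$.
\end{proof}

\subsection{The Jordan algebra}
Fix a minimal element $E$. Fix $h$ as in Proposition~\ref{prop:triple}, and $F\in\nf_{-2}$ with $[E,F]=H$.

\begin{prop}\label{prop:division}
For every non-zero $e\in\nf_{\pm2}$ there is $f\in\nf_{\mp2}$ with $[e,f]=\pm H$.
\end{prop}

\begin{proof}
The two signs are interchanged on replacing $h$ by $h^{-1}$, so in each case below we take $e\in\nf_2$.

Suppose first that $e$ is cubic. By \eqref{eq:rho} it is minimal, so Proposition~\ref{prop:triple} provides a grading element $h'$ for $e$. It is enough to arrange that $h'=h$. The filtration of $V$ by $h'$-weights is
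\[
0\subseteq\im e^2\subseteq\im e\cap\ker e\subseteq\im e+\ker e\subseteq\ker e^2\subseteq V.
\]
The element $h$ preserves it, and $h'$ acts on its factors by scalars. So the derived subgroup $Q$ of $\grp{h,h'}$ is unitriangular, hence nilpotent of exponent $p$. It has finite index in a finitely generated group, so it is a finite $p$-group. It centralizes $e$, since $h$ and $h'$ both preserve the line $\Fp e$. By Hall's theorem, a $Q$-conjugate of $h'$ lies in the same abelian complement of $Q$ as $h$. We may therefore assume that $h$ and $h'$ commute.

Now $V$ is a direct sum of strings $W\oplus eW\oplus\dots\oplus e^iW$. Here $W=W_{i,a}$ is the space of vectors of $h'$-weight $-i$ and $h$-weight $a$ that are killed by $e^{i+1}$. The terms of a string are the images of idempotents of equal rank. Give the weights $0,\pm1,\pm2$ the costs $0,1,3$ respectively. Weighted by rank, the total cost of $V$ is $2\rho_h$ for $h$ and $2\rho_{h'}$ for $h'$, and
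\[
\rho_h-\rho_{h'}=\rho(E)-\rho(e)<\epsilon.
\]
On a string with $a=-i$, the elements $h$ and $h'$ agree. Any other string has $h$-weights $(-2,0)$, or $(0,2)$, or a single non-zero weight. It has at most two terms, and its cost for $h$ exceeds its cost for $h'$ by at least $1$. Hence $\rk(h-h')\leq4\epsilon<\delta$, and $h=h'$ by Lemma~\ref{lem:gap}.

Now let $e\in\nf_2$ be any non-zero element. We show that it is cubic. Choose an open $D\leq U_1$ normalized by $h$ and $\exp(e)$, and put $R:=D\grp{\exp e}$. Take $0\neq b\in\nf_{-2}(D)$. By the first case, $[a,b]=H$ for some $a\in\nf_2$. As $[a,e]=0$, conjugation by $\exp(b)\exp(-a)\exp(b)\in\Cc$ carries $e$ to
\[
e':=\tfrac12\ad(b)^2e=-\tfrac12\ad(b)\ad(e)b.
\]
This element has weight $-2$ and lies in the span of $\Ad(R)\nf_{-2}(D)$. Since $R=R^+R^0R^-$, the part of that span of weight $-2$ is $\nf_{-2}(D)$. Hence $\exp(e')\in U_1$, as required.
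\end{proof}

For $0\neq a\in\nf_2$, with $[a,f]=H$, put $w_a:=\exp(a)\exp(-f)\exp(a)\in\Cc$. Then $\Ad(w_a)$ maps $\nf_{-2}$ bijectively onto $\nf_2$, and it agrees there with $\frac12\ad(a)^2$. Polarization gives $[\nf_2,[\nf_2,\nf_{-2}]]\subseteq\nf_2$, and likewise with the signs reversed. So $\nf_{-2}\oplus[\nf_2,\nf_{-2}]\oplus\nf_2$ is a Lie algebra graded by $\ad(H)$. By Tits' construction \cite{Ti62},
\[
J:=\nf_2,\qquad a\circ b:=\tfrac12[[a,F],b],
\]
is a Jordan algebra with unit $E$. Its multiplication algebra is generated by the operators $\ad([a,f])$ with $a\in\nf_2$ and $f\in\nf_{-2}$. Its quadratic operators are
\[
Q_a=\tfrac14\ad(a)^2\ad(F)^2=\Ad(w_aw_E^{-1})|_J\qquad(a\neq0).
\]
These are bijective, so $J$ is a division algebra. We give $J$ the topology of the subgroup $\exp(J)$ of $\Cc$.

\begin{cor}\label{cor:centre}
The centre $K$ of $J$ is a local field. The centralizer of $h$ in $\Cc$ acts on $J$ by $K$-semilinear maps.
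\end{cor}

\begin{proof}
The subgroup $J_0:=\nf_2(U)$ is compact and open in $J$, and its topology agrees with the norm topology. By Proposition~\ref{prop:triple}(1), $J$ is not discrete. Each $Q_a$ is continuous, being conjugation by an element of $\Cc$. So is multiplication by $a$, which equals $\frac12(Q_{a+E}-Q_a-1)$.

Let $(J_n)$ be a base of open subgroups of $J_0$. For fixed $n$, the group $J_0$ is the union over $k$ of the closed subgroups $\{a\in J_0\mid a\circ J_k\subseteq J_n\}$. One of these is open by Baire's theorem. Hence multiplication is jointly continuous. For small $a$, the Jordan powers of $a$ stay in $J_0$ and tend to zero geometrically in norm. The geometric series then shows that inversion is continuous at $E$. Any non-zero element of $J$ may be taken as the unit, which changes inversion only by a homeomorphism $Q_a$. So inversion is continuous everywhere, and Theorem~\ref{thm:Pet} applies.

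The centralizer of $h$ permutes the operators $\ad([a,f])$. It therefore normalizes their commutant, which is $K$.
\end{proof}

\section{Locally narrow t.d.l.c. groups}

\subsection{Linearity}

\begin{thm}\label{thm:linear}
Assume \eqref{eq:standing} and $p\geq11$. Then an open subgroup of $U$ has a faithful continuous finite dimensional representation over a local field.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:char}, we may assume that $pV=0$ and use $h$, $J$ and $K$ as above. Fix an open subgroup $D\leq U$ normalized by $h$.

\smallskip
\emph{Step 1: a field acting on $V_2$.}
Choose a small non-zero $t\in K$, and put $g:=w_tw_E^{-1}$. This element commutes with $h$, and it acts on $J$ as the scalar $t\circ t$. On $V_2$ it acts as the product $\frac14t^2F^2$, computed in $A$. This has norm less than $1$ if $t$ is small enough. So $V_2$ is a locally compact vector space over the local field $\mathbf k:=\Fp((g))$, and it is therefore finite dimensional.

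For $0\neq a\in J$, the elements $g^n\exp(a)g^{-n}$ of $\exp(J)$ tend to $1$. By \eqref{eq:distortion}, they pass down the series $(N_i)$ in bounded steps. So there is $l$ such that $\exp(J)$ meets $N_i\setminus N_{i+l}$ for all large $i$. Thus
\begin{equation}\label{eq:syndetic}
V_2\cap(L_j\setminus L_{j+l})\neq\emptyset\qquad\text{for all }j.
\end{equation}
Now apply Lemma~\ref{lem:cell}(1) to the sections $\gamma_n(D)/\gamma_{n+k}(D)$. It shows that every vector of $V_2$ is represented, modulo an arbitrarily small lattice, by a sequence in $\exp(J)$. Hence an element of $\Cc$ that centralizes $J$ acts trivially on $V_2$.

\smallskip
\emph{Step 2: removing field automorphisms.}
For $u\in D$ and $a\in J$, let $\Phi(u)a$ be the component of $\Ad(u)a$ of weight $2$. Write $u=n_-mn_+\in D^-D^0D^+$. Then
\[
\Phi(u)=\Ad(m)|_J\qquad\text{and}\qquad\pi_2u\pi_2=m\pi_2.
\]
So $\Phi(u)$ is a bijection, semilinear for some automorphism $\theta(u)$ of $K$.

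Let $y=\exp(b)\in D$ with $b^3=0$. The function $s\mapsto\Phi(uy^s)$ on $\Fp$ is a polynomial of degree at most $4$. Spaces of semilinear maps belonging to distinct automorphisms are independent. So for each automorphism $\theta$, the function that equals $\Phi(uy^s)$ where $\theta(uy^s)=\theta$, and is zero elsewhere, is again a polynomial of degree at most $4$. If it is non-zero, it has at most four zeros. As $p>8$, only one $\theta$ can occur. Thus $\theta(uy)=\theta(u)$.

Hence $\theta(u)=1$ for every $u$ in the subgroup generated by these elements $y$. For such $u$, the element $m$ commutes with $g$ on $J$, and so on $V_2$ by Step 1. The closure $D_1$ of this subgroup is normal in $D$ and contains $\exp\nf_2(D)\neq1$. So it is open. By continuity,
\begin{equation}\label{eq:corner}
\pi_2u\pi_2\text{ is $\mathbf k$-linear on }V_2\text{ for every }u\in D_1.
\end{equation}

\smallskip
\emph{Step 3: passing from $V_2$ to $V$.}
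Take $c$ for $D_1$ as in Lemma~\ref{lem:module}(2). Choose $n>c+l$ so large that $\pi_2L_{j+n}\subseteq L_{j+c+l}$ for all $j$. Let $T$ be a transversal in $D_1$ for an open normal subgroup that acts trivially on every $L_j/L_{j+n}$. Then
\begin{equation}\label{eq:span}
L_{j+c}\subseteq\operatorname{span}(Tv)+L_{j+n}\qquad\text{for all }v\in L_j\setminus L_{j+1}.
\end{equation}
Define
\[
\iota:V\to V_2^T,\quad v\mapsto(\pi_2av)_{a\in T},\qquad\text{and}\qquad\kappa:V_2^T\to V,\quad(v_b)_{b\in T}\mapsto\sum_bbv_b.
\]
Let $v\in L_j\setminus L_{j+1}$. By \eqref{eq:syndetic} and \eqref{eq:span}, some vector in $\operatorname{span}(Tv)$ is congruent modulo $L_{j+n}$ to a vector of $V_2\setminus L_{j+c+l}$. Its image under $\pi_2$ is non-zero, so $\iota$ is injective.

Applying \eqref{eq:span} to the vectors given by \eqref{eq:syndetic} shows that
\[
L_{j+l+c}\subseteq\kappa\big((V_2\cap L_j)^T\big)+L_{j+l+c+1}\qquad\text{for all }j.
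\]
By iteration and compactness, $L_{j+l+c}\subseteq\kappa((V_2\cap L_j)^T)$. So $\kappa$ is surjective.

By \eqref{eq:corner}, $\iota u\kappa$ is a $\mathbf k$-linear endomorphism of $V_2^T$ for each $u\in D_1$, and it depends continuously on $u$. Therefore $\iota(V)=\im(\iota\kappa)$ is a finite dimensional $\mathbf k$-space. The action of $D_1$ transported to it by $\iota$ is $\mathbf k$-linear and continuous, and it is faithful by Lemma~\ref{lem:module}(3).
\end{proof}

\subsection{Decomposition theorems}\label{sec:decomp}

\begin{prop}\label{prop:global}
Let $p\geq11$, let $U$ be a narrow pro-$p$ group that is not virtually abelian, and let $U\leq G\leq\Comm(U)$. Suppose that for some finite $S\subseteq G$, the group $\grp{U,S}$ normalizes no open subgroup of $U$. Then $G$ has a smallest non-trivial closed normal subgroup. This subgroup is open and is a topologically simple algebraic group over a local field.
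\end{prop}

\begin{proof}
A non-trivial closed subgroup of $\Comm(U)$ with open normalizer is not discrete, since otherwise its elements would have open centralizers. By Lemma~\ref{lem:basic}(1), it is therefore open.

By Theorem~\ref{thm:linear}, we may apply Theorem~\ref{thm:CS} to $G$. A solvable just infinite group is virtually abelian, so $R$ is not open, and hence $R=1$. The direct factors of $G'$ are open, so there is only one. If $G'$ were compact, it would be finitely generated and would have a characteristic open subgroup inside $U$. That subgroup would be normal in $G$, contrary to the hypothesis. So $G'$ is a topologically simple algebraic group. Every non-trivial closed normal subgroup of $G$ is open, so it meets $G'$ non-trivially and hence contains it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
If (1) fails, Proposition~\ref{prop:global} applies with $G=\Comm(U)$.
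\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
Let $U$ be a narrow open pro-$p$ subgroup of the non-elementary group $G$. Second countable t.d.l.c. groups with an open solvable subgroup are elementary \cite[Theorem 8.1]{W15e}, so $U$ is not virtually abelian. The kernel $G_1$ of the conjugation map $G\to\Comm(U)$ consists of the elements with open centralizer. It is characteristic, and it is discrete because it meets $U$ trivially. We may thus regard $G/G_1$ as a subgroup of $\Comm(U)$ containing $U$.

Suppose that $\grp{U,S}$ normalized an open subgroup of $U$ for every finite $S\subseteq G/G_1$. Then $G/G_1$ would be a countable increasing union of open profinite-by-discrete subgroups, and $G$ would be elementary. So Proposition~\ref{prop:global} applies to $G/G_1$. Let $G_2$ be the preimage in $G$ of the subgroup it provides. Then $G_2$ is open and characteristic, and $G_2/G_1$ is as claimed.
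\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
The group is not discrete, since narrow groups are infinite. It is second countable by the Kakutani--Kodaira theorem, and it is not elementary by \cite[Proposition 6.3]{W15e}. In Theorem~\ref{thm:decomp}, topological simplicity forces $G_1=1$ and $G_2=G$.
\end{proof}

\end{document}
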